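# Global regularity and finite-time blow-up for Maxwell–Stefan diffusion

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bothe proved that the isobaric, isothermal Maxwell–Stefan system is well posed locally in time. We prove large-data global well-posedness on an open set of friction laws and Gibbs energies, for every number of species and in every dimension. This set contains the ternary, additive and affine Darken classes solved in 2026, and on it every weak solution is smooth. In dimensions one and two we also prove global well-posedness for ideal mixtures with constant diffusivities whose ratios are below 3. Conversely, in every dimension we construct an ideal mixture with smooth positive composition-dependent diffusivities for which a smooth solution blows up in finite time.

## 1. Setting and results

Let $\Omega\subset\mathbb R^d$, $d\ge1$, be a bounded smooth domain, and put
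$$\Sigma=\{x\in[0,1]^n:\textstyle\sum x_i=1\},\qquad E=\{v\in\mathbb R^n:\sum v_i=0\}.$$
The mole fractions $x(y,t)\in\Sigma$ and the fluxes $J_i\in\mathbb R^d$ satisfy
$$\partial_tx+\operatorname{div}J=r(x),\qquad \sum_iJ_i=0,\qquad (B_f(x)J)_i:=\sum_{j}f_{ij}(x)(x_jJ_i-x_iJ_j)=-x_i\nabla\mu_i, \tag{MS}$$
with $J_i\cdot\nu=0$ on $\partial\Omega$ and $x(0)=x^0$.

The frictions $f_{ij}=f_{ji}$ are the inverse Maxwell–Stefan diffusivities. They are smooth and positive on $\Sigma$; as in [B1, §3], they may depend on the composition. We write $f_-$ and $f_+$ for their minimum and maximum over $i\ne j$ and $x\in\Sigma$. The Gibbs energy is $G=\sum x_i\log x_i+G^{ex}$ with $G^{ex}$ smooth, so that
$$x_i\nabla\mu_i=\nabla x_i+x_i\Big(\nabla[\partial_iG^{ex}(x)]-\sum_kx_k\nabla[\partial_kG^{ex}(x)]\Big).$$
The mixture is *ideal* if $G^{ex}=0$. The reaction term $r:\Sigma\to E$ is smooth, with $r_i\ge0$ where $x_i=0$.

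By Lemma 1 below, $J=-A(x)\nabla x$ with $A$ smooth on $\Sigma$. A *weak solution* is a $\Sigma$-valued $x\in L^2(0,T;H^1)\cap H^1(0,T;(H^1)')$ satisfying the usual variational formulation.

### Previous results

Theorem 1 of [B1] gives a unique local strong solution for strongly convex $G$ and strictly positive data in $W_p^{2-2/p}$, $p>(d+2)/2$; see also [HMPW]. For ideal mixtures with constant frictions, global weak solutions exist [JS]. Weak–strong uniqueness [HJT, GHJ] and partial regularity [BRZ] are known.

Large-data global smooth solutions were first obtained for three species with two equal frictions [BGS]. The best results I know are Bothe's 2026 theorems. They concern ideal, non-reacting mixtures with compatible Sobolev data, and cover:

- $n=3$ with arbitrary constant frictions [B3];
- additive frictions $f_{ij}=g_i+g_j$ [B2];
- multiplicative frictions $f_{ij}=g_ig_j$, and the affine Darken class $f_{ij}=D_{\rm mix}/(d_id_j)$ with $d_i=\sigma(x)+\tau(x)\delta_i$ [B4].

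For $n\ge4$ the constant matrices covered form $n$-parameter families, a null set among all friction matrices. The paper [B5] treats a ternary model coupled to Darcy flow.

### New results

Call $f$ **separable** if for every $I\subset\{1,\dots,n\}$ with $|I|\ge2$ there are constants $(a_i)_{i\in I}$, not all equal, and functions $b_i$ on $\Sigma$ such that
$$(a_i-a_j)f_{ij}(x)=b_i(x)-b_j(x)\qquad(i\ne j\in I). \tag{S}$$
All the classes above are separable. Take $(a,b)=(g,g^2)$ in the additive case and $(a,b)=(-1/g,g)$ in the multiplicative case; if $g$ is constant on $I$, any $a$ works. Every constant ternary $f$ is multiplicative. In the Darken case take $a=\delta$ and $b_i=D_{\rm mix}(\delta_i-\delta_1)/(d_1d_i)$.

The class also contains the $(2n-3)$-parameter family $f_{ij}=(b_i-b_j)/(a_i-a_j)$ with $a,b$ strictly increasing, familiar from Manakov's integrable rigid body.

Call $f$ **pinched** if
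$$\frac{f_+-f_-}{f_++f_-}<\frac1{\sqrt{n(d+1)}}. \tag{P}$$
This imposes no algebraic structure. For four species in $\mathbb R^3$ it reads $f_+/f_-<5/3$.

**Theorem 1.** *Let $n\ge2$, $d\ge1$, and let $f^0$ be separable or pinched. There is $\varepsilon=\varepsilon(f^0,d)>0$ such that, if $\|f-f^0\|_{C^0(\Sigma)}+\|G^{ex}\|_{C^2(\Sigma)}\le\varepsilon$, the following hold for all $\Omega$ and $r$.*

*(a) Every measurable $x^0:\Omega\to\Sigma$ has a global weak solution.*

*(b) Every weak solution is $C^\infty$ on $\overline\Omega\times(0,T)$, and $\|\nabla x(t)\|_\infty\le C(1+t^{-1/2})$ with $C$ independent of the solution and of $T$.*

*(c) If $x^0\in C(\overline\Omega;\Sigma)$, the weak solution is unique.*

The number $\varepsilon$ does not depend on the data. In low dimensions there is also an explicit condition that does not depend on $n$.

**Theorem 2.** *Let the mixture be ideal, $r=0$, and $f$ constant. Suppose that $d=1$ and $f_+/f_-<1+2\sqrt2$, or that $d=2$ and $f_+/f_-<3$. Then every $x^0\in C(\overline\Omega;\Sigma)$ has a unique global weak solution, and it is smooth for $t>0$.*

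The data in [B1] are continuous, so under either theorem the local solution of [B1] is global. Some hypothesis on the coefficients is necessary.

**Theorem 3.** *Let $\Omega$ be the unit ball of $\mathbb R^d$, $d\ge1$, and let $G^{ex}=0$, $r=0$. There exist $n$, smooth positive frictions on $\Sigma$, a time $T<\infty$, and a solution $x\in C^\infty(\overline\Omega\times[0,T))$ with $\inf x_i>0$ for all $i$, such that $x(0,t)$ has no limit as $t\uparrow T$ and $\|\nabla x(t)\|_\infty\ge c(T-t)^{-1/2}$ near $T$.*

*For all large $d$ one can take $n=6$ and $|f_{ij}-1|\le C/\sqrt d$, with $C$ an absolute constant.*

Thus Theorem 1 of [B1] has no unconditional global version, even on an interval, and the order $d^{-1/2}$ in (P) is optimal. The frictions in Theorem 3 depend on the composition. Ideal mixtures with $n\ge4$ and *constant* frictions outside Theorems 1 and 2 are not settled here.

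**Credit for methods.** The interlacing roots and the stabilized truncation entropy of §3.1 are due to Bothe [B2] in the additive case. We extend them to (S), to weak solutions and to the closed simplex. Regularized entropies and $\varepsilon$-regularity appear in [BRZ]. The shifted entropy and a reduction to ancient solutions appear in [B5]. Condition (P) is of Koshelev type [K]. The use of Fisher information to exclude blow-up is inspired by [GS]. Reading the coefficients off a self-similar solution follows the counterexamples for general parabolic systems in [SJ] ($d\ge3$) and [M] ($d=2$).

## 2. Entropy and small-excess regularity

**Lemma 1.** *Given $n$ and $0<f_-\le f_+$, there are $\delta,c>0$ such that $H(x)=n+\sum(x_i+\delta)\log(x_i+\delta)\ge0$ satisfies*
$$H''(x)(B_f(x)J,J)\ge c|J|^2$$
*for all $x\in\Sigma$, $J\in E$ and symmetric $f_{ij}\in[f_-,f_+]$.*

*Proof.* Keep the numbers $f_{ij}$ fixed, so that $B_f$ is linear in $x$. Put $\tilde x=x+\delta\mathbf 1$, $u_i=J_i/\tilde x_i$ and $N^2=\sum J_i^2/\tilde x_i$. Since $\sum\tilde x_iu_i=0$,
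$$H''(x)(B_f(\tilde x)J,J)=\tfrac12\sum f_{ij}\tilde x_i\tilde x_j(u_i-u_j)^2\ge f_-N^2.$$
The difference $B_f(\tilde x)-B_f(x)=\delta B_f(\mathbf 1)$ contributes at most $C\delta|J|\sum|J_i|/\tilde x_i\le C\sqrt\delta N^2$. Take $\delta$ small. ∎

Fix any friction law $f^0$ and put $A^0=(B_{f^0}|_E)^{-1}$. Then $H''(v,A^0v)\ge c|v|^2$ on $E$.

Let $Q_\rho=B_\rho\times(-\rho^2,0)$. An **$\eta$-solution** in $Q_\rho$ is a $\Sigma$-valued $x$ with $\nabla x\in L^2$ and
$$\partial_tx+\operatorname{div}J=R,\qquad|J+A^0(x)\nabla x|\le\eta|\nabla x|,\qquad R\in L^\infty .$$
If $\Theta$ is $C^{1,1}$ on a compact convex set containing the range of $x$, mollification gives
$$\partial_t\Theta(x)+\operatorname{div}(\Theta'(x)J)=\nabla[\Theta'(x)]:J+\Theta'(x)R. \tag{1}$$
For small $\eta$ and $\bar x\in\Sigma$, apply this to $H(x|\bar x)=H(x)-H(\bar x)-H'(\bar x)(x-\bar x)\simeq|x-\bar x|^2$ and test with a cutoff. This gives
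$$\int_{Q_{\rho/2}}|\nabla x|^2\le C\rho^{-2}\int_{Q_\rho}|x-\bar x|^2+C\rho^2\int_{Q_\rho}|R|^2. \tag{2}$$
By (2) and the Aubin–Lions lemma, $\eta_k$-solutions in $Q_\rho$ with $\eta_k+\|R_k\|_\infty\to0$ subconverge in $L^2(Q_{\rho/2})$ to a $0$-solution with $R=0$. The gradients and fluxes converge weakly.

Define the excess
$$\Phi(\rho)=\Big(\frac1{|Q_\rho|}\int_{Q_\rho}|x-(x)_{Q_\rho}|^2\Big)^{1/2}+\rho\|R\|_\infty^{1/2}.$$

**Lemma 2.** *There are $\eta_1,\epsilon_1,C>0$ such that every $\eta_1$-solution with $\Phi(\rho)\le\epsilon_1$ satisfies $\Phi(\rho')\le C(\rho'/\rho)^{1/2}\Phi(\rho)$ for $\rho'\le\rho$.*

*Proof.* By scaling and iteration it suffices to prove $\Phi(\theta)\le\theta^{1/2}\Phi(1)$ for one fixed $\theta<1/4$. Suppose this fails along a sequence with $\eta_k\to0$ and $\Phi_k(1)\to0$.

By (2), the functions $(x_k-(x_k)_{Q_1})/\Phi_k(1)$ subconverge in $L^2(Q_{1/2})$ to a solution of $v_t=A^0(\bar x)\Delta v$, for some $\bar x\in\Sigma$. This constant-coefficient system is strongly parabolic for the scalar product $H''(\bar x)$, uniformly in $\bar x$. So $v$ has a uniform Lipschitz bound in $Q_{1/4}$, and $\limsup\Phi_k(\theta)/\Phi_k(1)\le C\theta$. This is a contradiction if $C\theta<\theta^{1/2}$. ∎

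An **ancient solution** is a $0$-solution with $R=0$ in every $Q_\rho$. A **blow-down** is a limit of $x(\lambda_ky,\lambda_k^2t)$ with $\lambda_k\to\infty$. Blow-downs exist and are ancient solutions. If one of them is constant, then $\Phi(\lambda_k)\to0$, and Lemma 2 shows that $x$ is constant.

**Lemma 3.** *Suppose all ancient solutions are constant. Then there are $\eta_2,\theta_2\in(0,1)$ such that every $\eta_2$-solution in $Q_\rho$ with $\rho^2\|R\|_\infty\le\eta_2$ satisfies $\Phi(\theta_2\rho)\le\epsilon_1$.*

*Proof.* Otherwise rescaling gives $\frac1k$-solutions in $Q_k$ with $\|R_k\|_\infty\to0$ and $\Phi_k(1)>\epsilon_1$. They subconverge to a nonconstant ancient solution. ∎

## 3. Two Liouville theorems

**Proposition 4.** *If $f^0$ is separable or pinched, every ancient solution is constant.*

In this section we write $f$ for $f^0$.

### 3.1 The separable case

Suppose not. Among nonconstant ancient solutions choose $x$ whose essential range has an affine hull of least dimension. Let $x^\infty$ be a blow-down. It is nonconstant and takes values in that hull. We shall find a linear function that vanishes identically on $x^\infty$ but not on $x$. This contradicts minimality.

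**Step 1: grouping species.** Call $I$ *decoupled* if $m_I=\sum_Ix_i$ is constant, $\sum_IJ_i=0$, and
$$-\nabla x_i=\sum_{j\in I}f_{ij}(x_jJ_i-x_iJ_j)+c_I(x)J_i\qquad(i\in I)$$
for some continuous $c_I\ge0$. The full index set is decoupled. Choose a minimal decoupled $I$ for which $(x_i)_{i\in I}$ is nonconstant. Then $|I|\ge2$ and $m_I>0$. The last term can be absorbed by replacing $f_{ij}$ with $f_{ij}+c_I/m_I$, which preserves (S) with the same $a$.

Let $\alpha_1<\dots<\alpha_m$ be the values of $a$ on $I$, with level sets $I_p$. By (S), $b_i$ depends only on the group of $i$. Hence, for $i\in I_p$, $j\in I_q$ and $p\ne q$, the quantity $F_{pq}=m_If_{ij}+c_I$ depends only on $p,q$ and $x$. Put $X_p=\sum_{I_p}x_i/m_I$ and $\mathcal J_p=\sum_{I_p}J_i/m_I$. Summing over groups gives
$$\partial_tX+\operatorname{div}\mathcal J=0,\qquad-\nabla X=B_F(X)\mathcal J,\qquad(\alpha_p-\alpha_q)F_{pq}=\beta_p-\beta_q, \tag{3}$$
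for some functions $\beta_p$, with $0<F_-\le F_{pq}\le F_+$. These relations pass to the blow-down $X^\infty$.

If $X$ were constant, then $\mathcal J=0$ by Lemma 1. Each $I_p$ would then be decoupled, contradicting the choice of $I$. So $X$ is nonconstant. If $X_p\equiv0$, then (3) gives $\mathcal J_p=0$. We delete such groups and relabel.

**Step 2: a root with a scalar flux.** Consider the linear functionals
$$P_z(X)=\sum_pX_p\prod_{q\ne p}(z-\alpha_q).$$
For $X$ in the simplex, this is a monic polynomial in $z$ whose signs at the $\alpha_p$ alternate weakly. So it has roots $z_l(X)\in[\alpha_l,\alpha_{l+1}]$, $1\le l<m$. They depend continuously on $X$. They determine $X$, because $P_{\alpha_p}(X)$ is a nonzero multiple of $X_p$.

Let $k$ be the first index for which $\zeta:=z_k(X(y,t))$ is nonconstant. Put $z_*=\operatorname{ess\,inf}\zeta<\alpha_{k+1}$ and fix $z^*\in(z_*,\alpha_{k+1})$. The constant roots $z_l$, $l<k$, differ from all the $\alpha_p$, because no $X_p$ vanishes identically.

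Let $K$ be the set of points of the simplex that have these first $k-1$ roots and satisfy $z_k\ge z_*$. With $w_z=(-1)^{m-1-k}P_z$, we have on $K$
$$w_z(X)=(z-z_k(X))\,\omega_z(X),\qquad\omega_z=\prod_{l\ne k}|z-z_l|\in[c,C]\qquad(z_*\le z\le z^*). \tag{4}$$
So $K$ is defined by $P_{z_l}=0$ for $l<k$ and $w_{z_*}\le0$. It is compact and convex, and it contains the ranges of $X$ and $X^\infty$. Where $z_k\le z^*$, this root is simple. It is therefore smooth there, with differential $-w_{z_k}/\omega$, where $\omega=\omega_{z_k}$.

Let $\beta(\cdot)$ interpolate the points $(\alpha_p,\beta_p)$ piecewise linearly. For $z\in(\alpha_k,\alpha_{k+1})$ the slopes $\gamma_p=(\beta_p-\beta(z))/(\alpha_p-z)$ lie in $[F_-,F_+]$. By antisymmetry and (3),
$$\sum_p\frac{(B_F(X)\mathcal J)_p}{z-\alpha_p}=\frac12\sum_{p,q}\frac{(\beta_p-\beta_q)(X_q\mathcal J_p-X_p\mathcal J_q)}{(z-\alpha_p)(z-\alpha_q)}=\sum_{p,q}\gamma_p\frac{X_p\mathcal J_q-X_q\mathcal J_p}{z-\alpha_q}.$$
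Equivalently,
$$-w_z(\nabla X)=(\gamma\cdot X)\,w_z(\mathcal J)-(\gamma\cdot\mathcal J)\,w_z(X).$$
This pointwise identity extends to $z=\alpha_k$ by continuity. Taking $z=\zeta$ yields
$$w_\zeta(\mathcal J)=D\nabla\zeta\quad\text{on }\{\zeta<z^*\},\qquad D=\omega/(\gamma\cdot X)\in[c,C]. \tag{5}$$

**Step 3: a scalar energy inequality.** For $\kappa\in(z_*,z^*)$ define on $K$
$$u=(\kappa-z_k)_+,\qquad\Theta_1=\int_{z_*}^\kappa(w_z(X))_+\,dz,\qquad\Theta_2=u^2H,$$
where $H$ is the entropy of Lemma 1 for (3). By (4), $\Theta_1\simeq u^2$. Both $\Theta_1$ and $\Theta_2$ are $C^{1,1}$. Their derivatives vanish on $\{u=0\}$, and on $\{u>0\}$
$$\Theta_1'=\int_{z_k}^\kappa w_z\,dz,\qquad\Theta_2'=u^2H'+\frac{2uH}{\omega}w_{z_k}.$$
From (5), Lemma 1 and $|\mathcal J|\simeq|\nabla X|$ we obtain
$$\nabla[\Theta_1']:\mathcal J=-D|\nabla u|^2,$$
$$\nabla[\Theta_2']:\mathcal J\le-cu^2|\nabla X|^2+C|\nabla u|^2+Cu|\nabla u||\nabla X|,$$
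$$|\Theta_1'\mathcal J|+|\Theta_2'\mathcal J|\le Cu(|\nabla u|+u|\nabla X|).$$
For a large constant $M$, the function $\Theta=M\Theta_1+\Theta_2\simeq u^2$ therefore satisfies $\nabla[\Theta']:\mathcal J\le-c(|\nabla u|^2+u^2|\nabla X|^2)$.

Test (1) with $\chi^2$, where $\chi$ has compact support in $y$, and absorb the flux by Young's inequality. For a.e. $t_1<t_2<0$,
$$\int u^2\chi^2\Big|_{t_2}+\int_{t_1}^{t_2}\!\!\int|\nabla u|^2\chi^2\le C\int u^2\chi^2\Big|_{t_1}+C\int_{t_1}^{t_2}\!\!\int u^2(|\nabla\chi|^2+|\chi\chi_t|). \tag{6}$$
The constant does not depend on $\kappa$. The same inequality holds with $\zeta$ replaced by $\zeta^\infty=z_k(X^\infty)$.

**Step 4: the root is constant on the blow-down.** Let $0<h<z^*-z_*$. Let $Y_j$ be the measure of
$$\{\zeta<z_*+\tfrac h2(1+2^{-j})\}\cap Q_{\rho(1+2^{-j})/2},$$
divided by $|Q_\rho|$. Inequality (6) and the parabolic Sobolev inequality give De Giorgi's recursion $Y_{j+1}\le C16^jY_j^{1+2/(d+2)}$. Hence there is $\nu_0>0$, independent of $h$ and $\rho$, such that $Y_0\le\nu_0$ implies $\zeta\ge z_*+h/2$ a.e. in $Q_{\rho/2}$.

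By the definition of $z_*$, this conclusion is false for large $\rho$. So $Y_0>\nu_0$ for all $\rho\ge\rho(h)$. Passing to the blow-down and then letting $h\to0$, we get
$$|\{\zeta^\infty=z_*\}\cap Q_\rho|\ge\nu_0|Q_\rho|\qquad\text{for all }\rho>0. \tag{7}$$

As $h\to0$, the functions $(z_*+h-\zeta^\infty)_+/h$ converge boundedly to the indicator $\phi$ of $\{\zeta^\infty=z_*\}$. So $\phi$ satisfies (6). An indicator with $\nabla\phi\in L^2_{loc}$ depends on $t$ only. Taking $\chi=\chi_0(y/\rho)$ with $\rho\to\infty$ gives $\phi(t_2)\le C\phi(t_1)$, so $\phi$ is nonincreasing. By (7), $\phi=1$ on a set of positive measure in every $(-\rho^2,0)$. Hence $\phi\equiv1$.

Thus $w_{z_*}(X^\infty)\equiv0$. But $w_{z_*}(X)\not\equiv0$ by (4), since $\zeta$ is nonconstant. This is the required linear function. ∎

### 3.2 The pinched case

Let $\bar f=(f_++f_-)/2$, let $\epsilon$ be the left side of (P), and put $\tau=\epsilon\sqrt n$. On $E$ we have $B_f=\bar f(1+B_\gamma)$ with $|\gamma_{ij}|\le\epsilon$. At the $k$-th vertex of $\Sigma$,
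$$|B_\gamma J|^2=\sum_{i\ne k}\gamma_{ik}^2|J_i|^2+\Big|\sum_{i\ne k}\gamma_{ik}J_i\Big|^2\le\tau^2|J|^2.$$
For fixed numbers $\gamma_{ij}$, $B_\gamma(x)$ is linear in $x$, so this bound holds on all of $\Sigma$.

Thus $|\nabla x+\bar fJ|\le\tau|\bar fJ|$. Expanding the squares shows that this is equivalent to $|S|\le\tau|\nabla x|$, where $S=\nabla x+(1-\tau^2)\bar fJ$. After rescaling time, $\partial_tx=\Delta x-\operatorname{div}S$.

Let $T=-t$ and $\Psi=(4\pi T)^{-d/2}e^{-|y|^2/4T}$. Put
$$v=x-\int x\Psi,\qquad V=\int|v|^2\Psi,\qquad W=\int|\nabla v|^2\Psi.$$
The polynomial growth bound (2) justifies using this weight, and
$$\tfrac12V'=-W+\int S:\Big(\nabla v-v\otimes\frac y{2T}\Big)\Psi.$$
Integration by parts and the Gaussian Poincaré inequality $V\le2TW$ give
$$\int\Big|\nabla v-v\otimes\frac y{2T}\Big|^2\Psi=W+\frac{d}{2T}V\le(d+1)W.$$
With $\beta=1-\tau\sqrt{d+1}>0$ we obtain $V'\le-2\beta W\le-\beta V/T$. Therefore $V(t)\le(t/t_0)^\beta V(t_0)$ for $t_0<t<0$. Since $V$ is bounded, letting $t_0\to-\infty$ gives $V=0$. So $\nabla x=0$ and $x$ is constant. ∎

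## 4. Proof of Theorem 1

We have $|A-A^0|\le C\varepsilon$. Near a boundary point, write $\Omega=\{y_d>\varphi(y')\}$ with $\nabla\varphi$ small. Flatten the boundary by the volume-preserving shear $y_d\mapsto y_d-\varphi(y')$, and reflect $x$ evenly. By the no-flux condition, the result is an $\eta$-solution with $\eta\le C(\varepsilon+\|\nabla\varphi\|_\infty)$.

Choose $\varepsilon$, and then finitely many small charts, so that $\eta\le\min(\eta_1,\eta_2)$. Near $\partial\Omega$, cylinders and $\Phi$ refer to these charts.

**A regularity criterion.** Suppose $\rho$ is small and $\Phi(\rho)\le\Phi_0\le\epsilon_1$ on all cylinders of radius $\rho$ with vertex in $\overline\Omega\times[t-\rho^2,t]$. Then
$$x\text{ is smooth on }\overline\Omega\times(t-\rho^2,t],\qquad\rho\|\nabla x(t)\|_\infty\le C\Phi_0. \tag{8}$$
Indeed, Lemma 2 and Campanato's characterization give a scale-invariant parabolic $C^{1/2}$ bound for $x$. On cylinders of radius $c\rho$, the matrix $A(x)$ is thus Hölder continuous and strongly elliptic for a constant scalar product $H''(\bar x)$. The Schauder estimate for linear divergence-form systems with conormal boundary condition [DZ] makes $\nabla x$ Hölder continuous and gives the bound.

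The system now reads $x_t-A(x)\Delta x=F(x,\nabla x)$, $\partial_\nu x=0$, with $F$ smooth. Classical Schauder theory [LSU, Ch. VII] gives smoothness.

**Proof of (b).** By Proposition 4 and Lemma 3, (8) applies with $\rho=c\min(1,\sqrt t)$.

**Proof of (a).** Extend the coefficients to a neighbourhood $\mathcal U$ of $\Sigma$ in $\{\sum x_i=1\}$ on which the spectrum of $A$ stays in the right half-plane. Let $x^0$ be smooth and $\Sigma$-valued, and let $p>\max(d,2)$. Amann's theorem [A] gives a maximal solution in $C([0,T^*);W^{1,p})$, smooth for $t>0$. It is global if, on bounded time intervals, it stays bounded in $W^{1,p}$ and in a compact subset of $\mathcal U$.

Put $f_{ii}=1$ and $s_i=\sum_jf_{ij}x_j$, which is positive on $\mathcal U$ after shrinking $\mathcal U$. Then (MS) gives
$$J_i=-s_i^{-1}\nabla x_i+x_iV_i,\qquad|V_i|\le C|\nabla x|. \tag{9}$$
Also $r_i\ge-C|x^-|$ where $x_i<0$. Testing with the negative parts gives
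$$\frac d{dt}\|x^-\|_2^2+c\|\nabla x^-\|_2^2\le C\int(1+|\nabla x|^2)|x^-|^2.$$
Since $\nabla x$ is locally bounded in time with values in $L^p$, interpolation and Gronwall's lemma give $x^-=0$. Thus $x$ stays in $\Sigma$, and (b) gives $T^*=\infty$.

For measurable $x^0$, approximate in $L^2$ by smooth $\Sigma$-valued data. The entropy $H$ bounds the solutions in $L^2(0,T;H^1)\cap H^1(0,T;(H^1)')$. The Aubin–Lions lemma gives a weak solution in the limit.

**Proof of (c).** Let $x^0$ be continuous. For $y_0\in\overline\Omega$ and small $t$, test the identity for $H(x|x^0(y_0))$ with $\chi^2$, where $\chi=e^{-|y-y_0|/\sqrt t}$. Gronwall's lemma gives
$$\sup_{t'\le t}\int|x(t')-x^0(y_0)|^2\chi^2\le C\int|x^0-x^0(y_0)|^2\chi^2+Ct^{1+d/2}=o(t^{d/2}),$$
uniformly in $y_0$. By (8) with $\rho=\sqrt t/2$,
$$\text{every weak solution is smooth for small }t>0,\text{ and }\sqrt t\,\|\nabla x(t)\|_\infty\to0\text{ as }t\to0. \tag{10}$$

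Let $x,\tilde x$ be weak solutions with datum $x^0$, with $\tilde x$ smooth for $t>0$. Put $w=x-\tilde x$ and $\mathcal H=\int H(x|\tilde x)\simeq\|w\|_2^2$. Then
$$\mathcal H'=\langle w_t,H'(x)-H'(\tilde x)\rangle+\langle\tilde x_t,H'(x)-H'(\tilde x)-H''(\tilde x)w\rangle.$$
The gradient of the first test function is $H''(x)\nabla w+O(|w||\nabla\tilde x|)$, and that of the second is $O(|w||\nabla w|+|w|^2|\nabla\tilde x|)$. Also $J-\tilde J=-A(x)\nabla w+O(|w||\nabla\tilde x|)$. With $\Lambda=1+\|\nabla\tilde x\|_\infty^2$, this gives
$$\mathcal H'+c\|w\|_{H^1}^2\le C\Lambda\|w\|_2^2,\qquad\|w_t\|_{(H^1)'}^2\le C\|w\|_{H^1}^2+C\Lambda\|w\|_2^2. \tag{11}$$

Let $N=\int_0^{t_1}\|w\|_2^2\,dt/t$. From $\|w\|_2^2\le\|w\|_{H^1}\|w\|_{(H^1)'}$ and Hardy's inequality,
$$N\le2\|w\|_{L^2(0,t_1;H^1)}\|w_t\|_{L^2(0,t_1;(H^1)')}<\infty.$$
By (11), the right side is at most $CN\sup_{t\le t_1}t\Lambda(t)$. By (10), $N=0$ for small $t_1$. Gronwall's lemma in (11) gives $w=0$ at later times. ∎

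## 5. Proof of Theorem 2

Take $f^0=f$. Criterion (8), the local existence and nonnegativity argument, and the proof of (c) did not use Proposition 4. It therefore suffices to prove $T^*=\infty$ for smooth data. Indeed, a continuous datum then has a weak solution by approximation. By (10) this solution is smooth at some small time. We continue it classically from there, and the proof of (c) gives uniqueness.

Delete the species of zero mass. By (9), the strong maximum principle and Hopf's lemma, the others are positive on $\overline\Omega$ for $t>0$. Rescale time so that $f_-=1$, and put $k=f_+$.

At each point, define on $\mathbb R^n$
$$\langle\phi,\psi\rangle=\sum x_i\phi_i\psi_i,\qquad(L\phi)_i=\sum_jf_{ij}x_j(\phi_i-\phi_j).$$
Let $\|\cdot\|$ be the associated norm, summed over spatial indices $a,b$. The operator $L$ is symmetric and kills constants, and $1\le L\le k$ on vectors of mean zero.

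The velocities $u_i=J_i/x_i$ and the vectors $g_i=\nabla\log x_i$ have mean zero, and (MS) says $g=-Lu$. Put
$$U^{ab}=\langle u^a,u^b\rangle,\qquad D^{ab}=\langle Lu^a,u^b\rangle,\qquad M^{ab}=\langle g^a,g^b\rangle,\qquad\iota=\operatorname{tr}M=\sum_i\frac{|\nabla x_i|^2}{x_i}.$$
Sum over repeated spatial indices. The continuity equation gives $x_i(\partial_t+u_i\cdot\nabla)g_i^a=-\partial_b(x_i\partial_au_i^b)$. Since $\partial_bg^a=\partial_ag^b$,
$$\partial_t\iota+\partial_b\big(\langle u^b,|g|^2\rangle+2\langle g^a,\partial_au^b\rangle\big)=-2\mathcal Q,\qquad\mathcal Q=-\langle\partial_ag^b,\partial_au^b\rangle. \tag{12}$$

**Coercivity of $\mathcal Q$.** Differentiating $g=-Lu$ gives
$$-\partial_ag^b=L\partial_au^b+\sigma^{ab},\qquad\sigma_i^{ab}=\sum_jf_{ij}x_jg_j^a(u_i^b-u_j^b).$$
By the symmetry of $f$, the mean of $\sigma^{ab}$ is $M^{ab}$. Differentiating $\sum x_iu_i=0$ shows that $\partial_au^b=D^{ab}+q^{ab}$ with $q^{ab}$ of mean zero. With $P=\operatorname{tr}(DM)$,
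$$\mathcal Q=\langle Lq^{ab},q^{ab}\rangle+P+\langle\sigma^{ab},q^{ab}\rangle.$$
Replacing $f_{ij}$ by $f_{ij}-\frac{k+1}2$ changes $\sigma_i^{ab}$ by a quantity independent of $i$, so it does not change the last term. Since $\sum x_ix_j|u_i-u_j|^2=2\operatorname{tr}U$, Cauchy–Schwarz gives
$$\mathcal Q\ge\|q\|^2+P-\tfrac{k-1}2\sqrt{2\operatorname{tr}M\operatorname{tr}U}\,\|q\|.$$

We claim that $\operatorname{tr}M\operatorname{tr}U\le dP$. For $d=1$ this follows from $U\le D$. For $d=2$, rotate so that $D=\operatorname{diag}(D_1,D_2)$. Write $M^{11}=\lambda_1D_1$ and $M^{22}=\lambda_2D_2$, where we may assume $1\le\lambda_1\le\lambda_2\le k$. We have $U^{11}\le D_1$. The inequality $(L-1)(k-L)\ge0$ gives $U^{22}\le(1-\vartheta)D_2$ with $\vartheta=(\lambda_2-1)/k$. Hence
$$2P-\operatorname{tr}M\operatorname{tr}U\ge\lambda_1D_1^2+\lambda_2(1+\vartheta)D_2^2-(\lambda_1+\lambda_2)D_1D_2.$$
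This form is nonnegative, because $(\lambda_2-\lambda_1)^2\le\lambda_2(\lambda_2-1)\le4\lambda_1\lambda_2\vartheta$ for $k\le4$. The claim follows.

The hypothesis of the theorem is exactly $\frac{k-1}2\sqrt{2d}<2$. Moreover $P\ge\iota^2/(kd)$ and $\|\sigma\|\le C\iota$. Therefore
$$\mathcal Q\ge c(\|q\|^2+\iota^2)\ge c'(\|\nabla g\|^2+\iota^2).$$

**The boundary term.** On $\partial\Omega$, each $g_i$ is tangential and $u_i\cdot\nu=0$. Differentiating the latter along $g_i$ bounds the normal flux in (12) by $C\iota$.

Integration by parts gives $\int x_i|g_i|^4=-\int x_i\operatorname{div}(|g_i|^2g_i)$, and hence $\int x_i|g_i|^4\le C\int x_i|\nabla g_i|^2$. With $\mathcal I=\int_\Omega\iota$, the $W^{1,1}$ trace inequality yields
$$\int_{\partial\Omega}\iota\le C\mathcal I+C\mathcal I^{1/2}\Big(\int_\Omega\|\nabla g\|^2\Big)^{1/2}.$$
Thus $\mathcal I'+c\int\iota^2\le C\mathcal I$.

**Continuation.** Suppose $T^*<\infty$. Since $|\nabla x|^2\le\iota$, we have $\nabla x\in L^4(\Omega\times(T^*/2,T^*))$. The parabolic Poincaré inequality, valid because $\partial_tx=-\operatorname{div}J$ with $|J|\le C|\nabla x|$, gives
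$$\Phi(\rho)^2\le C\rho^{-d}\int_{Q_\rho}|\nabla x|^2\le C\rho^{1-d/2}\|\nabla x\|_{L^4(Q_\rho)}^2.$$
For $d\le2$ this tends to zero with $\rho$, uniformly in the vertex. By (8), $\nabla x$ is bounded up to $T^*$, a contradiction. ∎

## 6. Proof of Theorem 3

We construct the solution first and the frictions afterwards. The singular time is shifted to $t=0$.

For $Y(s,t)\in\mathbb R^m$ put
$$\mathcal VY=Y+\tfrac2dsY_s,\qquad\mathcal DY=4sY_{ss}+2(d+2)Y_s.$$
Thus $\mathcal D$ is the radial Laplacian of $\mathbb R^{d+2}$, written in the squared radius. With $s=|y|^2$, $y\in\mathbb R^d$, the function $v=\mathcal VY$ satisfies
$$\partial_tv=\operatorname{div}\big(Y_t\otimes\tfrac yd\big),\qquad\nabla v=\mathcal DY\otimes\tfrac yd. \tag{13}$$

### 6.1 A discretely self-similar profile

Let $\Pi=\{s\ge0,\ t\le0\}\setminus\{(0,0)\}$ and $\varrho=s-t$. The quotient $\mathcal M$ of $\Pi$ by dilation with factor $e^{2\pi}$ is a compact annulus, with coordinates $\log\varrho$ mod $2\pi$ and $\sigma=s/\varrho\in[0,1]$. We identify $\mathbb C$ with $\mathbb R^2$.

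**Lemma 5.** *There is a smooth $Z:\Pi\to\mathbb R^8$, invariant under this dilation, such that $Z_t\cdot\mathcal DZ>0$ on $\Pi$ and $\mathcal VZ$ embeds $\mathcal M$.*

*Proof.* Put $T=-t$, and let $\xi\in\mathbb R^{d+2}$ satisfy $|\xi|^2=s/T$. Take a compactly supported cutoff $\chi$ equal to $1$ near $0$, and set
$$Z^1=\chi(T/s)\,(s^{\mathrm i}+t\,\mathcal Ds^{\mathrm i}).$$
At $t=0$ we have $Z^1_t=\mathcal DZ^1=(2d\,\mathrm i-4)s^{\mathrm i-1}\ne0$. So $Z^1_t\cdot\mathcal DZ^1$ is positive near $t=0$. For $t<0$ it has the form $T^{-2}q_1(\xi)$, with $q_1>0$ outside a ball.

For radial $W\in C_c^\infty(\mathbb R^{d+2};\mathbb C)$ and an integer $N$, the function $\tilde Z=T^{\mathrm iN}W(\xi)$ satisfies
$$T^2\tilde Z_t\cdot\mathcal D\tilde Z=-N\operatorname{div}\operatorname{Im}(\overline W\nabla W)+\tfrac12\operatorname{Re}\big((\xi\cdot\nabla\overline W)\Delta W\big). \tag{14}$$
The integral of the right side is $\frac d4\int|\nabla W|^2$.

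Choose a radial cutoff $0\le\vartheta\le1$ equal to $1$ on a ball outside which $q_1>0$. Let $Z^2=W_2(\xi)$ be real, radial and supported in that ball, and let $q_2$ be its contribution (14). Scale $W_2$ so that $q=q_1+q_2$ satisfies
$$c_0:=\int\vartheta q\Big/\int\vartheta>0.$$
Let $S$ be a smooth radial solution of $\Delta S=\vartheta(c_0-q)$. The right side has integral zero, so $\nabla S$ has compact support. Moreover
$$q+\Delta S=(1-\vartheta)q+c_0\vartheta>0.$$

Put $Z^3=N^{-1/2}T^{\mathrm iN}\vartheta_1e^{-\mathrm iS}$, where $\vartheta_1$ is a radial cutoff equal to $1$ on the support of $\nabla S$. By (14), its contribution is $\Delta S+O(1/N)$, with the error supported in a fixed compact set. For large $N$, the triple $(Z^1,Z^2,Z^3)$ has the required positivity.

Finally put $Z=(Z^1,Z^2,Z^3,\epsilon\varrho^{\mathrm i},\epsilon\sigma)$. Positivity persists for small $\epsilon>0$, because $\varrho^2Z_t\cdot\mathcal DZ$ is a function on the compact set $\mathcal M$. We have
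$$\mathcal V\varrho^{\mathrm i}=\varrho^{\mathrm i}(1+2\mathrm i\sigma/d),\qquad\mathcal V\sigma=\sigma+\tfrac2d\sigma(1-\sigma).$$
The first map is injective on $\mathcal M$ and an immersion for $\sigma>0$. The second supplies the missing rank at $\sigma=0$. ∎

### 6.2 Realizing a flux–force pair by positive frictions

Consider weights $\pi_i>0$ and spanning vectors $e_i\in\mathbb R^m$ with $|e_i|\le1$, $\sum\pi_i=1$ and $\sum\pi_ie_i=0$. For $v,p,q\in\mathbb R^m$ with $|v|\le\frac12$, put
$$x_i=\pi_i(1+e_i\cdot v),\qquad u_i=\frac{e_i\cdot p}{1+e_i\cdot v}.$$
Take $(v,p,q)=(\mathcal VY,Y_t,\mathcal DY)$ and $J_i=-x_iu_i\,y/d$. By (13), $(x,J)$ solves the ideal system with frictions $\varphi_{ij}$ provided that
$$\sum_j\varphi_{ij}x_ix_j(u_i-u_j)=\pi_i\,e_i\cdot q\qquad\text{for all }i. \tag{15}$$
This condition is linear in $\varphi$. If $p=q$, it is solved by $\varphi_{ij}\equiv1$.

**Lemma 6.** *Let $m\ge2$, and let $\mathcal K$ be a compact subset of $\{|p|^2+|q|^2=1,\ p\cdot q>0\}$. There are $n,\pi_i,e_i$ and $h\in(0,\frac12)$ such that (15) has a smooth, positive, symmetric solution $\varphi_{ij}(v,p,q)$. It is homogeneous of degree $0$ in $(p,q)$ and defined near $\{|v|\le h\}\times\mathbb R_{>0}\mathcal K$.*

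*Proof.* Partition the unit sphere into cells $C_i$ of diameter at most $h$ and normalized measure $\pi_i>0$. Let $e_i$ be their barycentres. For $|v|\le h$ and $(p,q)\in\mathcal K$ we have $|u_i-e\cdot p|\le3h$ on $C_i$. For small $h$, the $e_i$ span and $u$ is nonconstant. Put $F_i=\pi_ie_i\cdot q$.

We claim that, for small $h$,
$$\sum_{i\in I}F_i>0\quad\text{for every proper nonempty }I\text{ with }\min_Iu\ge\max_{I^c}u. \tag{16}$$
The sum equals $\int_Ue\cdot q$, where $U=\bigcup_IC_i$. With $\tau=\min_Iu$,
$$\{e\cdot p>\tau+3h\}\subset U\subset\{e\cdot p\ge\tau-3h\}.$$
Suppose (16) fails along a sequence $h\to0$, and pass to limits $p,q,\tau$.

- If $|\tau|<|p|$, the integrals converge to the integral over a cap centred at $p/|p|$. This is a positive multiple of $p\cdot q$.
- If $\tau\ge|p|$, then $U$ shrinks to $p/|p|$, where $e\cdot q>0$.
- If $\tau\le-|p|$, then $U^c$ shrinks to $-p/|p|$, and $\int_U=-\int_{U^c}>0$.

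Each case is a contradiction, which proves (16).

The left side of (15) defines a linear map from symmetric arrays $\varphi$ to $E$. It is onto, because the graph of pairs with $u_i\ne u_j$ is connected. So the positive arrays are mapped onto an open convex cone.

If $F$ were outside this cone, separation would give a nonconstant $\psi\in\mathbb R^n$ with $\psi\cdot F\le0$ and $(\psi_i-\psi_j)(u_i-u_j)\ge0$ for all $i,j$. Every nontrivial superlevel set of $\psi$ is then of the kind in (16). Hence
$$\psi\cdot F=\int\sum_{\psi_i>\lambda}F_i\,d\lambda>0,$$
a contradiction.

So (15) has a positive solution at every point of $\{|v|\le h\}\times\mathcal K$. By surjectivity it extends to a smooth positive solution nearby. Patch these by a partition of unity and extend by homogeneity. ∎

### 6.3 Localization in the ball

Let $\psi_1(s),\psi_2(s)$ be the first two radial Dirichlet eigenfunctions of the unit ball of $\mathbb R^{d+2}$:
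$$\mathcal D\psi_k=-\lambda_k\psi_k,\qquad\psi_k(0)=1,\qquad\psi_k(1)=0.$$
Put $\phi_k=\mathcal V\psi_k$. Then $\phi_k'=-\lambda_k\psi_k/(2d)$, so $\phi_1$ is strictly decreasing on $[0,1]$.

The Jacobian of $(e^{-\lambda_1t}\phi_1,e^{-\lambda_2t}\phi_2)$ is a nonvanishing multiple of $s(\psi_1'\psi_2-\psi_1\psi_2')$. Since $\psi_k'(0)=-\lambda_k/(2d+4)$, there is $s_1\in(0,\frac14)$ such that this Jacobian is nonzero for $0<s\le4s_1$.

Let $\chi(s)$ be a cutoff equal to $1$ on $[0,s_1]$ and supported in $[0,2s_1)$. On $[0,1]\times[-t_0,0]$ minus the origin, with $t_0\le1$, set
$$Y=\delta\big(e^{-\lambda_1t}\psi_1,\ e^{-\lambda_2t}\psi_2,\ \kappa\chi t,\ \kappa\chi Z\big),\qquad(v,p,q)=(\mathcal VY,Y_t,\mathcal DY).$$

**Choice of parameters.** The first two components of $p$ and $q$ agree, and their length is at least $c\delta$ for $s\le4s_1$. By compactness of $\mathcal M$, $Z_t\cdot\mathcal DZ\ge c(|Z_t|^2+|\mathcal DZ|^2)$. The third components, and the $Z$-components for $s\ge s_1$, are $O(\delta\kappa)$. Hence, for a fixed small $\kappa>0$,
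$$p\cdot q\ge c(|p|^2+|q|^2)>0\qquad(s\le4s_1),$$
with $c$ independent of $\delta$. Apply Lemma 6 to this cone, and then fix $\delta>0$ so that $|v|\le h$.

Let $w$ denote the first three components of $v$; it is smooth also at the origin. Along $[0,4s_1]\times\{0\}$ it is injective and has rank two. At $s=0$ the rank comes from $\phi_1'(0)\ne0$ and $w_3=\delta\kappa t$. Fix $t_0$ so small that $w$ embeds $[0,4s_1]\times[-t_0,0]$ and
$$\max_{s\ge4s_1}w_1<\min_{s\le3s_1}w_1. \tag{17}$$

Let $0\le\chi_1(s)\le1$ be a cutoff equal to $1$ on $[0,2s_1]$ and supported in $[0,3s_1)$. Put
$$\hat f_{ij}(s,t)=1+\chi_1(s)\big(\varphi_{ij}(v,p,q)-1\big).$$
These functions lie between positive constants. They satisfy (15) everywhere, because $p=q$ for $s\ge2s_1$.

**The frictions are smooth functions of the state.** Let $v_*$ lie in the closure $\mathcal C$ of the range of $v$. We show that $\hat f$ is a smooth function of $v$ near $v_*$.

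If $v_*$ is not a limit of values taken in $\{s\le3s_1\}$, then $\hat f=1$ wherever $v$ is near $v_*$.

Otherwise, by (17) and the embedding property, all $(s,t)$ with $v(s,t)$ near $v_*$ are close to a single point $(s_*,t_*)$, and $(s,t)$ is a smooth function of $w$ there. This settles the case $(s_*,t_*)\ne(0,0)$.

Near $(0,0)$, homogeneity gives $\hat f=\varphi(v,\varrho p,\varrho q)$. The first three components of $\varrho p$ and $\varrho q$ are smooth functions of $(s,t)$, hence of $w$. The others are $\delta\kappa\varrho Z_t$ and $\delta\kappa\varrho\mathcal DZ$. These are smooth nonvanishing functions on $\mathcal M$, hence smooth functions of $\mathcal VZ$ by Lemma 5. So $\hat f$ is again a smooth function of $v$ near $v_*$.

A partition of unity, using the value $1$ off $\mathcal C$, gives smooth positive symmetric functions on $\mathbb R^m$ that equal $\hat f_{ij}$ along $v$. Since $v\mapsto x$ is affine and injective, they define smooth positive frictions $f_{ij}$ on $\Sigma$.

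Thus $x_i=\pi_i(1+e_i\cdot v)\ge\pi_i/2$ is a smooth solution for $-t_0\le t<0$. Its flux vanishes on $|y|=1$, where $Y_t=0$. The function $\mathcal VZ(0,t)$ is nonconstant and periodic in $\log|t|$, so $x(0,t)$ has no limit as $t\uparrow0$. Evaluating (13) at $|y|^2=|t|$ gives $|\nabla x|\ge c|t|^{-1/2}$ for small $|t|$. This proves the first assertion.

### 6.4 Large dimensions

Put $\theta=d^{-1/2}$, and replace the profile of Lemma 5 by
$$Z=R^{\mathrm i},\qquad R=s+2d\,e^{\mathrm i\theta}t=|R|e^{-\mathrm i\alpha},\qquad\alpha\in[0,\pi-\theta].$$
The quantity $\beta=s/R=e^{\mathrm i\alpha}\sin(\alpha+\theta)/\sin\theta$ satisfies $|\beta|,|\partial_\alpha\beta|\le1/\sin\theta$. Direct computation gives
$$\frac{\mathcal DZ}{Z_t}=e^{-\mathrm i\theta}\Big(1+\frac{2+2(\mathrm i-1)\beta}d\Big)=1+O(d^{-1/2}),\qquad\mathcal VZ=|R|^{\mathrm i}e^{\alpha}\Big(1+\frac{2\mathrm i\beta}d\Big).$$
For large $d$, $\log|\mathcal VZ|$ is a function of $\alpha$ with positive derivative, and $\arg\mathcal VZ$ then determines $\log|R|$ mod $2\pi$. So $Z$ has the properties in Lemma 5, with values in $\mathbb R^2$.

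In §6.3 we now have $m=5$, and $|p-q|\le Cd^{-1/2}|p|$ once $\kappa$ is small. In place of Lemma 6, take $n=6$, $\pi_i=1/6$, and let the $e_i$ be the vertices of a regular simplex.

The linear map in (15) is onto $E$ for $|v|\le\frac12$ and $|p|=1$. Its Moore–Penrose inverse is smooth and bounded on this compact set, which does not depend on $d$. Applying it to $(\pi_ie_i\cdot(q-p))_i$ gives a smooth solution
$$\varphi_{ij}=1+O(|p-q|/|p|)=1+O(d^{-1/2}).$$
The patching in §6.3, carried out on sufficiently small neighbourhoods, preserves this bound. ∎
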